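\documentclass[11pt,oneside]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\me}{{\rm e}}
\newcommand{\dist}{\operatorname{dist}}
\newenvironment{pf}{\par{\bf Proof}.\ }{\hfill$\Box$\par\medskip}

\begin{document}

\begin{center}{\Large\bf Spreading speeds and the Freidlin--G\"artner formula\\[1mm]
for the Fisher--KPP free boundary problem\\[1mm]
in heterogeneous media of any dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
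\noindent{\bf Abstract.} We study the Fisher--KPP equation with a Stefan free boundary in a heterogeneous habitat in $\R^N$, with no symmetry assumption and with a growth rate that may change sign. We prove a spreading-vanishing dichotomy that requires no periodicity or stationarity. In stationary ergodic media, the range of every spreading population has the same deterministic convex asymptotic shape, which is given by a Freidlin--G\"artner formula. In periodic media, and in random media with finite range of dependence, planar fronts have a speed in every direction, with error estimates, and the problem homogenizes to a first order geometric motion. All results hold in every dimension. The main new estimate shows that the free boundary cannot run far ahead of the bulk of the population.

\noindent{\bf Keywords:} Fisher--KPP equation; Free boundary problem; Spreading-vanishing dichotomy; Periodic and random media; Spreading speed; Homogenization.

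\noindent{\bf AMS subject classifications}: 35K57, 35R35, 35B27, 35B40, 92D25.
\end{quote}

\section{Introduction}

A species that invades a new territory seldom meets a uniform one. Favorable and hostile patches alternate, and the edge of the occupied range advances through some of them and flows around others. One would like to know whether the invasion succeeds, and what speed and shape it finally takes. When the edge moves by the Stefan law, as proposed by Du and Lin \cite{DL}, the density $u$ and the range $\Omega(t)\subset\R^N$ satisfy
\begin{equation}
\left\{\begin{array}{ll}
u_t-\Delta u=f(x,u):=u\,g(x,u), & t>0,\ x\in\Omega(t),\\[1mm]
u=0,\quad u_t=\mu(x)|\nabla u|^2, & t>0,\ x\in\partial\Omega(t),\\[1mm]
u(0,\cdot)=u_0,\quad \Omega(0)=\Omega_0:=\{u_0>0\}. &
\end{array}\right.\tag{FB}
\end{equation}
Initial functions are always nonnegative, bounded, Lipschitz and not identically zero. We call the pair $(g,\mu)$ the \emph{medium}. Put $a=g(\cdot,0)$ and, for an open set $O$,
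\[
\lambda_1(O)=\inf\Big\{\int\big(|\nabla\phi|^2-a\phi^2\big):\ \phi\in H^1_0(O),\ \|\phi\|_2=1\Big\}.
\]
We assume that, for some constants $\Lambda\ge1$ and $\lambda,R_0>0$:
\begin{quote}
(H1) $g$ and $\mu$ are continuous, $|a|\le\Lambda$, $\Lambda^{-1}\le\mu\le\Lambda$, and
\[\Lambda^{-1}(s'-s)\le g(x,s)-g(x,s')\le\Lambda(s'-s)\quad\mbox{for } 0\le s\le s';\]
(H2) $\lambda_1(B_{R_0}(y))\le-2\lambda$ for every $y\in\R^N$.
\end{quote}
The model case is $f=u(a(x)-b(x)u)$. Condition (H2) holds if $\inf a>0$, but it also allows hostile patches. For periodic $a$ it means that the periodic principal eigenvalue of $-\Delta-a$ is negative, which is necessary for survival \cite{BHR}.

The free boundary may develop singularities, so we use the usual weak formulation. With $\ell=1/\mu$, it reads
\begin{equation}\label{weak}
E_t=\Delta u+f(x,u),\qquad u=E^+,\qquad E(0)=u_0-\ell\,\one_{\{u_0=0\}},
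\end{equation}
in the sense of distributions, and $\Omega(t):=\{u(t,\cdot)>0\}$. Let $X$ be the class of bounded functions $E\in C([0,\infty);L^1_{\rm loc}(\R^N))$ with $E^+\in H^1_{\rm loc}([0,\infty)\times\R^N)$. We use the same notation on other time intervals. The following facts are standard.

\begin{theo}\label{known}
{\rm(i)} Problem \eqref{weak} has a unique solution $E\in X$, and $u$ is continuous.

{\rm(ii)} Let $E_i\in X$, $u_i=E_i^+$ and $\partial_tE_i=\Delta u_i+F_i$ with $F_i\in L^2_{\rm loc}$, $i=1,2$. Then for $0\le\eta\in C_c^\infty(\R^N)$,
\begin{equation}\label{kato}
\frac d{dt}\int(E_1-E_2)^+\eta\le\int(u_1-u_2)^+\Delta\eta+\int_{\{E_1\ge E_2\}}(F_1-F_2)^+\eta .
\end{equation}
\end{theo}

For the construction of solutions see \cite{DG2,DDG}, and \cite{Car} for the $L^1$ theory with general initial values. Note that $\mu$ and $\Omega_0$ enter \eqref{weak} only through $E(0)$. The continuity of $u$ follows from \cite{DiB}. Inequality \eqref{kato} is Kato's inequality; it is the $L^1$ contraction principle for the Dirichlet problem \cite{Car}, applied to $\eta E_1$ and $\eta E_2$.

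In a homogeneous medium, (FB) is well understood. Du and Guo \cite{DG2} found the spreading speed. Du, Matano and Wang \cite{DMW} proved the dichotomy and showed by moving planes that a spreading front is asymptotically spherical. Unbounded initial ranges were treated in \cite{DDG}. In heterogeneous media, dichotomies and speeds have been obtained on the line or under radial symmetry: see \cite{DG1}, \cite{DLi} for periodic media, \cite{Liang} for almost periodic media, and \cite{DDL,DM} for media that are periodic in time. To our knowledge, both the dichotomy and the existence of a spreading speed have remained open for a general periodic habitat in the plane. The homogenization results of \cite{KM} concern the averaging of the latent heat in the absence of reaction, which is a different question.

Without a free boundary, the speed in a periodic medium is given by the formula of Freidlin and G\"artner \cite{FG}; see also \cite{Wei,Ros}. The linear methods available for KPP reactions do not apply to (FB), whose speed is not determined by the linearization at zero \cite{DL}. In this respect (FB) is closer to ignition reactions. For those, Zlato\v s \cite{Z} showed that fronts have bounded width when $N\le3$, and that this can fail when $N\ge4$. Lin and Zlato\v s \cite{LZ} and Zhang and Zlato\v s \cite{ZZ} built a theory of spreading in random media on such width estimates.

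We prove the following for (FB), for every $N\ge1$.
\begin{quote}
(i) Under (H1) and (H2) alone, a population with bounded initial range either stays in a bounded set and dies out, or fills $\R^N$ and converges to the positive steady state (Theorem \ref{dich}).

(ii) In a stationary ergodic medium, $\Omega(t)/t$ converges in the spreading case to a deterministic convex body, given by a Freidlin--G\"artner formula (Theorems \ref{shape} and \ref{FGthm}).

(iii) In periodic media and in media with finite range of dependence, planar fronts have a speed $c^*(e)$ in every direction $e$. On large scales the free boundary moves with normal velocity $c^*(\nu)$ (Theorems \ref{planar} and \ref{homog}).
\end{quote}

Our starting point is the idea by which Wang \cite[Proposition 3.1]{Wang}, following \cite{WZ}, obtained the dichotomy for a prey-predator system on an interval: \emph{a population that persists at one place forces the free boundary to move}. We give it a quantitative form in $\R^N$ that needs no regularity of the front (Proposition \ref{push}). We then prove a converse, which is the main new estimate: \emph{the front cannot reach a point unless the population has been of definite size nearby} (Proposition \ref{finger}). Together they replace both the moving planes and the restriction $N\le3$. The probabilistic part of the paper follows the schemes of \cite{LZ} and of \cite{AC,ZZ}.

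Section 2 contains basic properties of weak solutions and of the steady state. The two estimates just described and the dichotomy are proved in Section 3. Section 4 provides comparison principles for the positions of fronts. Ergodic media are treated in Section 5, and planar fronts and homogenization in Section 6. We close with a short discussion.

\section{Weak solutions and the corresponding elliptic problem}

Fix $m\ge\Lambda^2$ and consider initial functions $u_0\le m$. Then $f(x,m)\le0$, and $K=\Lambda(1+2m)$ bounds both $|g|$ and the Lipschitz constant of $f(x,\cdot)$ on $[0,m]$. Unless stated otherwise, positive constants $C,c,\dots$ depend only on $N,\Lambda,\lambda,R_0,m$. For a solution of \eqref{weak} we define the Duvaut transform \cite{Duv} and the \emph{arrival time} by
\[
w(t,x)=\int_0^tu(s,x)\,ds,\qquad T(x)=\inf\{t\ge0:\ x\in\Omega(t)\}.
\]
Integrating \eqref{weak} in time gives
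\begin{equation}\label{weq}
\Delta w(t)=E(t)-E(0)-\int_0^tf(x,u)\,ds .
\end{equation}
In particular $w(t)\in W^{2,q}_{\rm loc}$ for all $q<\infty$.

\subsection{Comparison and monotone solutions}

We call $E\in X$ a lower (upper) solution if $E_t=\Delta E^++F$, where $F\in L^2_{\rm loc}$ and $F\le f(x,E^+)$ (respectively $F\ge f(x,E^+)$). Put $\langle y\rangle=(1+|y|^2)^{1/2}$ and $\rho_x(y)=\me^{-\langle y-x\rangle}$.

\begin{lem}\label{comp}
Let $\chi\in C^\infty(\R^N)$, $0\le\chi\le1$. On a time interval $[s,t]$, let $E_1\le m$ be a lower solution and $E_2$ an upper solution, the inequalities for $F$ being required only where $\chi>0$. Suppose that $u_1\le u_2$ on $[s,t]\times\operatorname{supp}\nabla\chi$. Then for every $x$,
\[
\int(E_1-E_2)^+(t)\,\chi\rho_x\le \me^{(K+1)(t-s)}\int(E_1-E_2)^+(s)\,\chi\rho_x .
\]
\end{lem}

\begin{pf}
In \eqref{kato} take $\eta=\chi\rho_x\zeta(\cdot/n)$, where $\zeta$ is a cutoff equal to $1$ near the origin. The derivatives of $\chi$ contribute nothing, and those of $\zeta$ contribute $O(1/n)$. Moreover $\Delta\rho_x\le\rho_x$ and $(u_1-u_2)^+\le(E_1-E_2)^+$, and $F_1-F_2\le K(E_1-E_2)$ where $E_1\ge E_2$ and $\chi>0$. Let $n\to\infty$ and use Gronwall's inequality.
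\end{pf}

Since $m$ is arbitrary, the choice $\chi\equiv1$ gives the usual comparison principle. Except in Lemma \ref{media}, we always take $\chi\equiv1$.

\begin{lem}\label{struct}
The solution of \eqref{weak} satisfies $u\le m$ and $E(t)=u(t)-\ell\,\one_{\{u(t)=0\}}$ a.e. The set $\Omega(t)$ is nondecreasing in $t$, and equals $\{w(t)>0\}$ for $t>0$.
\end{lem}

\begin{pf}
Comparison with $-\ell$ and $m$ gives $-\ell\le E\le m$. Suppose that $u(s)>0$ on the closure of $B=B_r(x)$. The function $\phi(y)=[(r^2-|y-x|^2)^+]^3$ satisfies $\Delta\phi\ge-C_r\phi$. For small $\delta>0$, the function $\delta\me^{-(C_r+K)(t-s)}\phi-\ell\,\one_{\R^N\setminus B}$ is thus a lower solution lying below $E$ at time $s$. Hence $B\subset\Omega(t)$ for $t\ge s$, which proves the assertions on $\Omega(t)$. Finally, $\Delta w(t)=0$ a.e. on $\{w(t)=0\}$, so \eqref{weq} gives $E(t)=E(0)=-\ell$ there.
\end{pf}

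Thus two solutions remain ordered once their densities $u$ are ordered.

Let $\phi_y$ be the principal Dirichlet eigenfunction of $-\Delta-a$ in $B_{R_0}(y)$, with $\max\phi_y=1$, extended by zero. By elliptic estimates and Harnack's inequality, $|\nabla\phi_y|\le C$ and $\phi_y(y)\ge c$. Put $\theta=\lambda/\Lambda$; then $\theta<1$, since $\lambda_1\ge-\Lambda$. For $0<k\le\theta$ we have $\Delta(k\phi_y)+f(x,k\phi_y)\ge\lambda k\phi_y$ in $B_{R_0}(y)$. If $u(s)\ge\delta\phi_y$ with $\delta>0$, then $u$ solves the parabolic equation in this ball after time $s$. The ordinary maximum principle therefore yields
\begin{equation}\label{grow}
u(s)\ge\delta\phi_y\quad\Longrightarrow\quad u(s+t)\ge\min\{\delta\me^{\lambda t},\theta\}\,\phi_y\quad\mbox{for all }t\ge0 .
\end{equation}

For a nonempty set $A\subset\R^N$, let $u^A$ be the solution with initial function
\[u^A(0)=\theta\sup_{y\in A}\phi_y ,\]
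and let $T_A$ be its arrival time. Its initial range is $A+B_{R_0}$. By \eqref{grow} we have $u^A(t)\ge u^A(0)$, so by comparison $u^A$ is \emph{nondecreasing in $t$}. It is also nondecreasing in $A$.

\subsection{The positive steady state}

The increasing limit $p=\lim_{t\to\infty}u^{\R^N}(t)$ solves $-\Delta p=f(x,p)$ in $\R^N$, and
\[c\le p\le\Lambda^2,\qquad|\nabla p|\le C,\qquad u^A\le p\ \mbox{ for all }A.\]

\begin{prop}\label{steady}
{\rm(i)} Every solution of \eqref{weak} satisfies $u(t)\le(1+C\me^{-ct})p$.

{\rm(ii)} If $v_t-\Delta v=f(y,v)$ and $0<\delta\le v\le m$ in $[t-r,t]\times\overline B_r(x)$, then $|v(t,x)-p(x)|\le C\me^{-cr}$, where $c$ depends also on $\delta$.
\end{prop}

\begin{pf}
(i) For $k\ge1$, (H1) gives $f(x,kp)-kf(x,p)\le-(k-1)p^2/\Lambda$. Hence $(1+C\me^{-ct})p$ is an upper solution if $c\le\inf p/\Lambda$.

(ii) The function $z=v/p-1$ is bounded and solves $z_s-\Delta z-2\nabla\log p\cdot\nabla z+\beta z=0$, with a bounded coefficient $\beta\ge\delta/\Lambda$. For small $c$ and large $C$, the function $C\big(\me^{-c(s-t+r)}+\me^{c(\langle y-x\rangle-r)}\big)$ is an upper solution of this equation and dominates $|z|$ on the parabolic boundary. Evaluate it at $(s,y)=(t,x)$.
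\end{pf}

In particular, $p$ is the only bounded steady state with positive infimum; compare \cite{BHRo}.

\section{Long time behavior of $u$ and spreading-vanishing dichotomy}

We begin with the quantitative form of Wang's principle.

\begin{prop}\label{push}
For $0\le s<t$, the function $z=\int_s^tu\,d\sigma$ satisfies $|\nabla z|\le C_1(1+z)$. Consequently
\begin{equation}\label{harn}
1+z(y)\ge\me^{-C_1|x-y|}\big(1+z(x)\big)\quad\mbox{for all }x,y\in\R^N .
\end{equation}
\end{prop}

\begin{pf}
By \eqref{weq}, $\Delta z+\beta z=h$ in the whole of $\R^N$, with $|\beta|\le K$ and $|h|\le m+\Lambda$. Since $z\ge0$, the inhomogeneous Harnack inequality \cite[Theorems 8.17 and 8.18]{GT} gives $\sup_{B_1(x)}z\le C(1+z(x))$. The interior gradient estimate proves the first claim. It says that $\log(1+z)$ is Lipschitz, which is \eqref{harn}.
\end{pf}

Part (i) of the next lemma is the usual nondegeneracy argument for obstacle problems \cite{Caf}.

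\begin{lem}\label{nondeg}
There are $c_0>0$ and $L_0\ge2$ such that:

{\rm(i)} if $x\in\Omega(t)$ and $B_2(x)\cap\Omega_0=\emptyset$, then $\int_{B_2(x)}w(t)\ge c_0$;

{\rm(ii)} $\Omega(t)\subset\Omega(s)+B_{L_0(1+t-s)}$ for $0\le s\le t$.
\end{lem}

\begin{pf}
(i) In $O=\Omega(t)\cap B_1(x)$, \eqref{weq} gives $\Delta w(t)\ge\Lambda^{-1}-Kw(t)$. If $w(t)\le1/(2K\Lambda)$ in $B_1(x)$, then $w(t,y)-|y-x|^2/(4N\Lambda)$ is subharmonic in $O$ and positive at $x$. It is therefore positive at some point of $\partial O$, and this point must lie on $\partial B_1(x)$. In either case $\sup_{B_1(x)}w(t)\ge c$, and \eqref{harn} gives the bound on the integral.

(ii) Let $r=L_0(1+t-s)$ and suppose that $B_r(x)\cap\Omega(s)=\emptyset$. Lemma \ref{comp} with $E_2=0$, integrated in time, gives $\int_{B_2(x)}w(t)\le C\me^{(K+1)(t-s)-r/2}$. This is less than $c_0$ if $L_0$ is large, and then $x\notin\Omega(t)$ by (i).
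\end{pf}

Let $w_\infty=\lim_{t\to\infty}w(t)$ and $\Omega_\infty=\bigcup_t\Omega(t)$. By \eqref{harn}, either $w_\infty$ is locally bounded, or $w(t)\to\infty$ locally uniformly.

\subsection{Vanishing case ($w_\infty<\infty$)}

\begin{theo}\label{vanish}
Let $\Omega_0$ be bounded and $w_\infty<\infty$. Then $\lambda_1(\Omega(t))\ge0$ for all $t$, the set $\Omega_\infty$ is bounded, and $\|u(t)\|_\infty\to0$ as $t\to\infty$.
\end{theo}

\begin{pf}
If $\lambda_1(\Omega(t))<0$, there is a smooth connected open set $O\Subset\Omega(t)$ with $\lambda_1(O)<0$. A small multiple of its principal eigenfunction is a stationary lower solution in $O$ and lies below $u(t)$. Then $w_\infty=\infty$ in $O$, a contradiction.

By Lemma \ref{nondeg}(ii), $\Omega(t)$ is bounded, so $w=w(t)\in H_0^1(\Omega(t))$. Since $f\le au$, \eqref{weq} gives $\Delta w+aw\ge E(t)-E(0)$. As $wE(t)\ge0$, we obtain
\[
0\le\int\big(|\nabla w|^2-aw^2\big)\le\int wE(0)=\int_{\Omega_0}u_0w-\int_{\R^N\setminus\Omega_0}\ell w .
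\]
Since $w_\infty$ is bounded on $\Omega_0$, it follows that $w_\infty\in L^1(\R^N)$. Hence $\int_{B_2(x)}w_\infty<c_0$ for large $|x|$, and $\Omega_\infty$ is bounded by Lemma \ref{nondeg}(i).

Finally, $u$ is continuous and solves the parabolic equation where it is positive. Thus $u_t\le\Delta u+Ku$ in all of $\R^N$, and the heat kernel bound gives $\|u(t)\|_\infty\le C\int_{t-2}^{t-1}\|u(s)\|_1\,ds\to0$.
\end{pf}

\subsection{Spreading case ($w_\infty=\infty$)}

When $N\ge2$, the range could conceivably send long, almost empty fingers ahead of the population. The next proposition excludes this.

\begin{prop}\label{finger}
There are $\theta_0\in(0,\theta]$ and $R>0$ with the following property. If $B_R(x)\cap\Omega_0=\emptyset$ and $u\le\theta_0$ in $[0,t]\times B_R(x)$, then $x\notin\Omega(t)$.
\end{prop}

\begin{pf}
{\it Step 1: $w$ is bounded.} In $B_R(x)$ we have $f(\cdot,u)\ge(a-\lambda)u$ up to time $t$. So \eqref{weq} gives $\Delta w(t)+(a-\lambda)w(t)\le m+\Lambda$ there. Let $y\in B:=B_{R-R_0}(x)$. Multiply by $\phi_y$ and integrate over $B_{R_0}(y)$. Since $\partial_\nu\phi_y\le0$ and $\Delta\phi_y+a\phi_y\ge2\lambda\phi_y$, we get
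\[\lambda\int w(t)\phi_y\le(m+\Lambda)\int\phi_y .\]
Thus $w(t)\le(m+\Lambda)/\lambda$ somewhere in $B_{R_0}(y)$. By Proposition \ref{push} and the monotonicity of $w$ in time,
\begin{equation}\label{wM}
w+|\nabla w|\le M\quad\mbox{in }[0,t]\times B,
\end{equation}
where $M$ does not depend on $\theta_0$ or $R$.

{\it Step 2: a Wronskian identity for $w$ and $u=w_t$.} Let $\zeta\ge0$ be Lipschitz with compact support in $B$, and put $G(s)=\int_0^sf(\cdot,u)\,d\sigma$. Double integrals are over $(0,t)\times B$. By Lemma \ref{struct}, $Eu=u^2$ and $Ew=uw$; also $E(0)=-\ell$ in $B$. Testing \eqref{weq} with $u\zeta$, and \eqref{weak} with $w\zeta$, gives
\begin{align*}
-\iint\nabla w\cdot\nabla(u\zeta)&=\iint(u^2+\ell u-uG)\zeta,\\
-\iint\nabla u\cdot\nabla(w\zeta)&=\int u(t)w(t)\zeta-\iint(u^2+fw)\zeta .
\end{align*}
On subtracting, the terms $\zeta\nabla u\cdot\nabla w$ cancel, and we find
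\begin{equation}\label{wronsk}
\int\ell w(t)\zeta+2\iint u^2\zeta=\int u(t)w(t)\zeta+\iint(uG-fw)\zeta+\iint(w\nabla u-u\nabla w)\cdot\nabla\zeta .
\end{equation}
The linear part of the reaction drops out of $uG-fw$. Indeed, by (H1) and \eqref{wM},
\[
(uG-fw)(s)=u(s)\int_0^su(\sigma)\big[g(\cdot,u(\sigma))-g(\cdot,u(s))\big]d\sigma\le\Lambda\theta_0M\,u(s).
\]
Moreover,
\[
\Big|\int_0^t(w\nabla u-u\nabla w)\,ds\Big|=\Big|w(t)\nabla w(t)-2\int_0^tu\nabla w\,ds\Big|\le3Mw(t).
\]
Fix $\theta_0\le\theta$ with $\theta_0(1+\Lambda M)\le1/(2\Lambda)$. Since $\ell\ge1/\Lambda$, \eqref{wronsk} implies
\begin{equation}\label{hole}
\int w(t)\zeta\le C_2\int w(t)|\nabla\zeta|,\qquad C_2=6\Lambda M .
\end{equation}

{\it Step 3: conclusion.} Let $J(r)=\int_{B_r(x)}w(t)$ and $R=R_0+n+3$, where $n$ is an integer. Radial cutoffs in \eqref{hole} give $J(r)\le C_2\big(J(r+1)-J(r)\big)$ for $r\le n+1$. Therefore
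\[J(2)\le(1+1/C_2)^{-n}M|B_{n+2}|.\]
For large $n$ this is less than $c_0$, and Lemma \ref{nondeg}(i) shows that $x\notin\Omega(t)$.
\end{pf}

We can now show that the monotone solutions have fronts of bounded width.

\begin{theo}\label{width}
For all nonempty sets $A,A'$, all $x,y\in\R^N$ and all $t\ge0$,
\begin{gather}
|T_A(x)-T_A(y)|\le C(1+|x-y|),\label{lip}\\
c\dist(x,A)-C\le T_A(x)\le C(1+\dist(x,A)),\label{lin}\\
0\le p(x)-u^A(t,x)\le C\me^{-c(t-T_A(x))},\label{relax}\\
T_A(x)\le\sup_{A'}T_A+T_{A'}(x)+C.\label{sub}
\end{gather}
\end{theo}

\begin{pf}
Write $v=u^A$ and suppose that $t>T_A(x)$. There is a point $y_0\in B_{R+2R_0}(x)$ with $v(t,y_0)\ge\theta_0$. If $B_R(x)$ meets $A+B_{R_0}$, this follows from $v(t)\ge v(0)$. Otherwise it follows from Proposition \ref{finger} and the monotonicity of $v$.

Hence $\int_t^{t+\tau}v(s,y_0)\,ds\ge\theta_0\tau$ for all $\tau>0$. By \eqref{harn} we can fix a constant $\tau$ such that $\int_t^{t+\tau}v\,ds\ge1$ on $\overline B_1(x)$. Using monotonicity again and letting $t\downarrow T_A(x)$, we obtain
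\begin{equation}\label{low}
v(s,y)\ge1/\tau\quad\mbox{for }s\ge T_A(x)+\tau,\ \ |y-x|\le1 .
\end{equation}
Since $T_A=0$ on $A$, iteration shows that $T_A$ is finite, and proves \eqref{lip} and the upper bound in \eqref{lin}. The lower bound follows from Lemma \ref{nondeg}(ii).

If $t\ge T_A(x)+\tau(r+2)+r$, then $v\ge1/\tau$ in $[t-r,t]\times\overline B_r(x)$. So Proposition \ref{steady}(ii) gives \eqref{relax}.

Finally, by \eqref{lip}, \eqref{low} and \eqref{grow}, at time $\sup_{A'}T_A+C$ we have $v\ge\theta\phi_y$ for every $y\in A'$. Comparison with $u^{A'}$ gives \eqref{sub}.
\end{pf}

In terms of the Hausdorff distance $d_H$, \eqref{lin} and \eqref{sub} imply
\begin{equation}\label{haus}
|T_A-T_{A'}|\le C\big(1+d_H(A,A')\big).
\end{equation}

\begin{theo}\label{dich}
Assume {\rm(H1)} and {\rm(H2)}, and let $\Omega_0$ be bounded. Exactly one of the following holds.

{\rm(i)} Vanishing: $\Omega_\infty$ is bounded and $\|u(t)\|_\infty\to0$.

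{\rm(ii)} Spreading: $B_{ct}\subset\Omega(t)\subset B_{Ct}$ for large $t$, and $u(t)\to p$ locally uniformly.

\noindent Spreading occurs if and only if $\lambda_1(\Omega(t))<0$ for some $t$. In that case $u(t_0)\ge u^{\{0\}}(0)$ for some $t_0$.
\end{theo}

\begin{pf}
If $w_\infty<\infty$, apply Theorem \ref{vanish}. Otherwise $\overline B_{R_0}\subset\Omega(t)$ for some $t$. Then $\lambda_1(\Omega(t))<0$, and \eqref{grow} gives $u(t_0)\ge\theta\phi_0$ for some $t_0$. Consequently $u^{\{0\}}(t-t_0)\le u(t)\le(1+C\me^{-ct})p$ for $t\ge t_0$. Now (ii) follows from Theorem \ref{width} and Lemma \ref{nondeg}(ii).
\end{pf}

\section{Comparison principles}

We now show that the future position of a front is determined, up to a logarithmic delay, by its present position nearby. As in the comparison principle \cite[Proposition 2.1]{Wang}, we use the fact that $kv$ is an upper solution of the logistic equation when $v$ is a solution and $k>1$. To preserve the Stefan condition we also speed up time by the factor $k$, as was done for semi-waves in \cite{DL}.

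\begin{lem}\label{scale}
Let $v=u^A$, and let $V$ be the corresponding solution of \eqref{weak}, so that $v=V^+$. For $k\ge1$ and $t_*\ge0$, the function $\overline E(t)=\big(V+(k-1)v\big)(t_*+kt)$ is an upper solution. It satisfies $\overline E\ge-\ell$ and $\overline E^+(t)=kv(t_*+kt)$.
\end{lem}

\begin{pf}
We have $\overline E_t=\Delta(kv)+kf(x,v)+k(k-1)v_t$. Here $v_t\in L^2_{\rm loc}$ is nonnegative, and $kf(x,v)\ge f(x,kv)$.
\end{pf}

\begin{lem}[Comparison of fronts]\label{front}
There is $L\ge L_0$ with the following property. Let $u$ be any solution, with arrival time $T$, and let $t_1,t_2,s\ge0$. If
\[
T(x)\le t_1+s\qquad\mbox{and}\qquad T_A\le t_2\ \mbox{ on }\ \{T\le t_1\}\cap B_{L(1+s)}(x),
\]
then $T_A(x)\le t_2+s+C\log(2+s)$.
\end{lem}

\begin{pf}
Let $v=u^A$, $\delta=1/(2+s)$ and $k=(1+\delta)/(1-\delta)$, so that $ks\le s+2$. By Proposition \ref{steady}(i), there is $\tau=C\log(2+s)$ such that $u(t_1+\tau)\le(1+\delta)p$. Let $r=L'(1+s)$, with $L'\ge2$ to be fixed below, and choose $L$ so that $r+L_0(1+\tau)\le L(1+s)$ for all $s\ge0$.

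By Lemma \ref{nondeg}(ii), each point of $O=\Omega(t_1+\tau)\cap B_r(x)$ lies within distance $L_0(1+\tau)$ of $\Omega(t_1)\cap B_{L(1+s)}(x)$. By the hypothesis, \eqref{lip} and \eqref{relax}, there is therefore $t_*=t_2+C\log(2+s)$ such that $v(t_*)\ge(1-\delta)p$ in $O$.

Let $\overline E$ be given by Lemma \ref{scale}. Then $\overline E(0)\ge E(t_1+\tau)$ in $O$ by the choice of $k$. The same inequality holds in $B_r(x)\setminus O$, where $E(t_1+\tau)=-\ell$. Lemma \ref{comp} now gives
\begin{equation}\label{small}
\int_{B_2(x)}\big(u(t_1+\tau+t)-kv(t_*+kt)\big)^+\le C\me^{(K+1)t-r/2},\qquad t\ge0 .
\end{equation}

Suppose that $v(t_*+ks)=0$ in $B_2(x)$. Then $B_2(x)$ does not meet $O$, so $u=0$ in $[0,t_1+\tau]\times B_2(x)$. Integrating \eqref{small} over $[0,s]$, we obtain
\[\int_{B_2(x)}w(t_1+\tau+s)\le C\me^{(K+1)s-r/2}<c_0,\]
provided that $L'$ is large. Since $x\in\Omega(t_1+\tau+s)$, this contradicts Lemma \ref{nondeg}(i). Hence $T_A\le t_*+ks$ at some point of $B_2(x)$, and \eqref{lip} completes the proof.
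\end{pf}

This reduces the study of general solutions to that of the solutions $u^A$.

\begin{lem}\label{data}
Suppose that $\Omega_0\subset A+B_r$ and $u(t_0)\ge u^A(0)$. Then for all $x$ and all $t\ge t_0$,
\begin{gather*}
|T(x)-T_A(x)|\le t_0+Cr+C\log\big(2+t_0+\dist(x,A)\big),\\
|u(t,x)-p(x)|\le C\me^{-c(t-t_0-T_A(x))}.
\end{gather*}
If $u_0\ge\delta>0$ on $A+B_{R_0}$, then $u(t_0)\ge u^A(0)$ holds with $t_0=\lambda^{-1}|\log(\theta/\delta)|$.
\end{lem}

\begin{pf}
We have $u^A(t-t_0)\le u(t)\le(1+C\me^{-ct})p$. This gives $T\le t_0+T_A$ and, by \eqref{relax}, the second estimate. By Lemma \ref{nondeg}(ii) and \eqref{lin}, $T_A\le C(1+r)$ on $\{T=0\}$. Lemma \ref{front} with $t_1=0$ and $s=T(x)$ then completes the first estimate. The last assertion follows from \eqref{grow}.
\end{pf}

We shall also need to know that the medium behind the front has little influence.

\begin{lem}[Comparison of media]\label{media}
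Let two media satisfy {\rm(H1)} and {\rm(H2)} and agree outside $A+B_D$. Then their arrival times satisfy $|T_A(x)-T_A'(x)|\le C\log(2+\dist(x,A))$, where $C$ depends also on $D$.
\end{lem}

\begin{pf}
Let $u$ and $v$ be the solutions $u^A$ in the two media, and let $p$ and $p'$ be the steady states. Put $s=T_A(x)$, and define $\delta$ and $k$ as in the proof of Lemma \ref{front}. Apply Proposition \ref{steady}(ii) in the second medium to the function $p$. It gives $r=R_0+D+C\log(2+s)$ such that $p\le(1+\delta)p'$ outside $A+B_r$. By \eqref{lin} and \eqref{relax}, there is $t_*=C\log(2+s)$ such that $v(t_*)\ge(1-\delta)p'$ in $A+B_{r+2}$.

Choose a smooth $\chi$, with values in $[0,1]$, equal to $0$ in $A+B_r$ and to $1$ outside $A+B_{r+1}$. On the support of $\nabla\chi$ we have $u(t)\le p\le kv(t_*+kt)$ for all $t$. Where $\chi>0$, the media agree and $E(0)=-\ell$. Lemmas \ref{comp} and \ref{scale} therefore give $u(t)\le kv(t_*+kt)$ where $\chi>0$. Since also $T_A'\le t_*$ in $A+B_{r+2}$, we conclude that $T'_A(x)\le t_*+ks\le T_A(x)+t_*+2$. Now use \eqref{lin} and exchange the two media.
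\end{pf}

\section{Asymptotic spreading speed}

Let $\mathcal M$ be the set of media satisfying (H1) and (H2) with fixed constants. It is a Polish space under locally uniform convergence. By \eqref{kato} and Proposition \ref{push}, the function $u^A(t)\in L^1_{\rm loc}$ and the number $\int_0^tu^A(s,x)\,ds$ depend continuously on the medium. This number is positive exactly when $T_A(x)<t$, so $T_A(x)$ is a Borel function on $\mathcal M$.

In this section $\PP$ is a probability measure on $\mathcal M$ that is invariant and ergodic under translations by $\Z^N$, or under translations by $\R^N$. A periodic medium corresponds to a Dirac mass. Any other lattice may replace $\Z^N$ in what follows.

\begin{theo}\label{shape}
There is a deterministic compact convex set $\W$, with $0$ in its interior, such that almost surely the following holds. For every spreading solution with bounded $\Omega_0$, and every $\ep\in(0,1)$,
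\[
(1-\ep)t\,\W\subset\Omega(t)\subset(1+\ep)t\,\W\quad\mbox{for large }t,\qquad
\lim_{t\to\infty}\ \sup_{(1-\ep)t\W}|u(t)-p|=0 .
\]
\end{theo}

\begin{pf}
By \eqref{sub}, for a suitable $C$ the function $d(x,y)=T_{\{x\}}(y)+C$ satisfies $d(x,z)\le d(x,y)+d(y,z)$. It is stationary, and is bounded by \eqref{lin}. By the subadditive ergodic theorem \cite{Kin}, $\gamma(\xi)=\lim_{n\to\infty}d(0,n\xi)/n$ exists almost surely for all $\xi\in\Z^N$. Since $|d(z,z+n\xi)-d(0,n\xi)|\le C(1+|z|)$ for all $z\in\R^N$, the limit is translation invariant, and hence deterministic.

By stationarity, \eqref{lip} and \eqref{lin}, the function $\gamma$ is subadditive, Lipschitz, homogeneous under multiplication by positive integers, and comparable to $|\xi|$. It therefore extends to a convex, positively homogeneous function on $\R^N$. Approximating directions by finitely many rational ones and using \eqref{lip}, we obtain almost surely
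\begin{equation}\label{gauge}
T_{\{0\}}(x)=\gamma(x)+o(|x|)\quad\mbox{as }|x|\to\infty .
\end{equation}
Put $\W=\{\gamma\le1\}$. By Theorem \ref{dich}, Lemma \ref{data} applies with $A=\{0\}$ to every spreading solution. Its first estimate gives $T(x)=\gamma(x)+o(|x|)$, which proves the inclusions. Its second estimate proves the convergence to $p$.
\end{pf}

Thus the spreading speed along a unit vector $\xi$ exists and equals $s^*(\xi)=1/\gamma(\xi)$. We next relate it to planar fronts. For a unit vector $e$, put $P_e=\{y:\ y\cdot e\le0\}$. Let $\Sigma$ be the set of $e$ for which $T_{P_e}(re)/r$ converges in probability to a constant as $r\to\infty$, and denote this constant by $1/c^*(e)$. By \eqref{lin}, $c\le c^*(e)\le C$. By Lemma \ref{data}, the same speed is obtained for every initial function lying between positive multiples of the indicator functions of two translates of $P_e$.

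Translating by a lattice vector and using \eqref{lip} and \eqref{haus}, we see that for a closed half-space $P$ with outer normal $e$,
\begin{equation}\label{stat}
T_P(x)\mbox{ is within }C\mbox{ of a variable with the law of }T_{P_e}(re),\quad r=\dist(x,P).
\end{equation}

\begin{theo}[Freidlin--G\"artner formula]\label{FGthm}
The set $\Sigma$ contains the outer normal of $\W$ at every boundary point where this normal is unique. Moreover,
\[
\W=\{x:\ x\cdot e\le c^*(e)\mbox{ for all }e\in\Sigma\},\qquad
s^*(\xi)=\inf_{e\in\Sigma,\ e\cdot\xi>0}\frac{c^*(e)}{e\cdot\xi}.
\]
\end{theo}

As in \cite{LZ}, the idea is that a large front is nearly planar near a regular point. We first prove a lemma that will be used again in Section 6. Recall that $q\in D^+\overline T(x)$ means $\overline T(y)\le\overline T(x)+q\cdot(y-x)+o(|y-x|)$, and that $D^-\overline T(x)$ is defined by the opposite inequality.

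\begin{lem}\label{tangent}
Fix a medium and a nonempty closed set $A$. Suppose that $T^\ep:=\ep T_{A/\ep}(\cdot/\ep)\to\overline T$ locally uniformly along a sequence $\ep\to0$. For $x\notin A$, $q\ne0$ and $h>0$ put
\[Q_h=\{y:\ q\cdot(y-x)\le-h\},\qquad\tau_h^\ep=\ep T_{Q_h/\ep}(x/\ep).\]

{\rm(i)} If $0\ne q\in D^+\overline T(x)$, then $\liminf_\ep\tau^\ep_h\ge h-o(h)$ as $h\to0$.

{\rm(ii)} If $q\in D^-\overline T(x)$, then $q\ne0$ and $\limsup_\ep\tau^\ep_h\le h+o(h)$ as $h\to0$.

\noindent The terms $o(h)$ depend on the medium only through $\overline T$.
\end{lem}

\begin{pf}
By \eqref{lin}, $t_0:=\overline T(x)>0$. Let $h<t_0$. In both parts we apply Lemma \ref{front} at the point $x/\ep$.

(i) Take $u=u^{Q_h/\ep}$, $t_1=0$, $s=\tau_h^\ep/\ep$, and the set $A/\ep$. By \eqref{lin}, $\tau^\ep_h\le C(\ep+h/|q|)$, and $\{T=0\}$ lies within distance $C$ of $Q_h/\ep$. At points of $Q_h$ within distance $O(h)$ of $x$ we have $\overline T\le t_0-h+o(h)$. So we may choose $t_2$ with $\limsup_\ep\ep t_2\le t_0-h+o(h)$. The lemma gives $t_0\le t_0-h+o(h)+\liminf_\ep\tau_h^\ep$.

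(ii) Take $u=u^{A/\ep}$, $t_1=(t_0-h)/\ep$ and $s=T^\ep(x)/\ep-t_1$, so that $\ep s\to h$. If $|y-x|<2Lh$ and $T^\ep(y)\le t_0-h$, then
\[q\cdot(y-x)\le-h+o(h)+o_\ep(1).\]
For small $\ep$ such points $y$ exist by Lemma \ref{nondeg}(ii), and this forces $q\ne0$. All of them lie within distance $o(h)+o_\ep(1)$ of $Q_h$. By \eqref{lin}, Lemma \ref{front} applies to the set $Q_h/\ep$ with $\ep t_2=o(h)+o_\ep(1)$, and it gives the claim.
\end{pf}

{\bf Proof of Theorem \ref{FGthm}}.\ By \eqref{gauge}, Lemma \ref{tangent} applies almost surely with $A=\{0\}$ and $\overline T=\gamma$. Let $\gamma$ be differentiable at $x\ne0$, and put $q=\nabla\gamma(x)$ and $e=q/|q|$. Given $\delta>0$, there is a deterministic $h$ such that $\limsup_{\ep\to0}|\tau_h^\ep/h-1|<\delta$ almost surely. Using \eqref{stat} with $r=h/(|q|\ep)$, we deduce that $T_{P_e}(re)/r\to|q|$ in probability. Thus $e\in\Sigma$ and $c^*(e)=1/|q|$. Euler's identity gives $\gamma(x)=q\cdot x=x\cdot e/c^*(e)$.

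On the other hand, $T_{\{0\}}\ge T_{P_e}$ for every $e$. By \eqref{gauge} and \eqref{stat}, it follows that $\gamma(x)\ge x\cdot e/c^*(e)$ for all $x$ and all $e\in\Sigma$. Hence $\gamma(x)=\sup_{e\in\Sigma}x\cdot e/c^*(e)$ almost everywhere. Both sides are Lipschitz, so equality holds everywhere. This proves both formulas.\hfill$\Box$

\section{Planar fronts and homogenization}

For $U\subset\R^N$, let $\F(U)$ be the $\sigma$-algebra generated by the restriction of the medium to $U$. It is countably generated. By Blackwell's theorem, a Borel function on $\mathcal M$ that depends only on this restriction is $\F(U)$-measurable. In this section we assume:
\begin{quote}
(H3) $\PP$ is invariant under $\Z^N$, and there is $D>0$ such that $\F(U)$ and $\F(U')$ are independent whenever $\dist(U,U')\ge D$.
\end{quote}
This implies ergodicity, and it holds trivially for periodic media. Constants may now depend on $D$. For $n\ge2$ put
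\[
\psi(n)=\log n\ \mbox{ in the periodic case},\qquad\psi(n)=n^{1/2}\log^{3/2}n\ \mbox{ otherwise}.
\]

We first bound the fluctuations of arrival times. The martingale method goes back to Kesten \cite{Kes}. Revealing the medium as the front advances is the method of Armstrong and Cardaliaguet \cite{AC}, also used in \cite{ZZ}.

\begin{lem}\label{fluct}
If $n\ge2$ and $\dist(x,A)\le n$, then for all $\sigma>0$,
\[
\PP\big(|T_A(x)-\EE T_A(x)|>\sigma\big)\le2\exp\Big(-\frac{\sigma^2}{Cn\log^2n}\Big).
\]
\end{lem}

\begin{pf}
Let $A'=A\cap B_{C'n}(x)$ with $C'$ large. By comparison, \eqref{lin} and Lemma \ref{front} with $t_1=0$, we have $0\le T_{A'}(x)-T_A(x)\le C\log n$. So we may assume that $A$ is bounded. Write $\tau=T_A(x)$, and fix an integer $n_1\le Cn$ such that $\tau\le n_1$ in every medium.

{\it Step 1: the filtration.} Let $S_j$ be the union of the cubes $z+[0,1)^N$, $z\in\Z^N$, that meet $\{u^A(j)>0\}$. The set $S_0$ is deterministic and contains $A$. By Lemma \ref{nondeg}(ii), $S_j\subset S_{j+1}\subset S_j+B_C$, so each $S_j$ has finitely many possible values.

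Suppose that $S_j=S$ in one medium, and that a second medium agrees with it on $S$. Replace the value $E=-\ell$ outside $S$ by the corresponding value for the second medium. The result solves \eqref{weak} in the second medium up to time $j$, with the same $u_0$. By uniqueness, $u^A$ is the same in both media up to time $j$. Hence $\one_{\{S_j=S\}}$ and $\one_{\{S_j=S\}}\min\{\tau,j\}$ are $\F(S)$-measurable. It follows that
\[\mathcal G_j=\big\{G:\ G\cap\{S_j=S\}\in\F(S)\mbox{ for every }S\big\}\]
is a filtration, and that $\min\{\tau,j\}$ is $\mathcal G_j$-measurable. Also $\EE[\,\cdot\,|\mathcal G_j]=\EE[\,\cdot\,|\F(S)]$ on $\{S_j=S\}$.

{\it Step 2: restarting at time $j$.} We claim that
\begin{equation}\label{restart}
|\tau-\min\{\tau,j\}-T_{S_j}(x)|\le C\log n .
\end{equation}
By \eqref{lip}, $T_A\le j+C$ on $S_j$. Since $\{T_A\le j\}\subset S_{j+1}$, we also have $T_{S_j}\le C$ on $\{T_A\le j\}$. The latter bound proves \eqref{restart} if $\tau\le j$. If $\tau>j$, one inequality follows from \eqref{sub}, and the other from Lemma \ref{front} with $t_1=j$ and $s=\tau-j$.

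{\it Step 3: the increments.} Fix a possible value $S$ of $S_j$, and put $Y=\EE[T_S(x)\,|\,\F(\R^N\setminus(S+B_D))]$. Lemma \ref{media}, applied under a regular conditional probability, gives $|T_S(x)-Y|\le C\log n$ almost surely. By (H3), $Y$ is independent of $\F(S)$. With $h(S)=\EE T_S(x)$, we deduce that $|\EE[T_S(x)|\F(S)]-h(S)|\le C\log n$. By \eqref{restart}, the martingale $M_j=\EE[\tau|\mathcal G_j]$ therefore satisfies
\[|M_j-\min\{\tau,j\}-h(S_j)|\le C\log n .\]
By \eqref{haus}, $|h(S_{j+1})-h(S_j)|\le C$. Thus $|M_{j+1}-M_j|\le C\log n$. Also $|M_0-\EE\tau|\le C\log n$, because $S_0$ is deterministic. Since $M_{n_1}=\tau$, Azuma's inequality completes the proof.
\end{pf}

\begin{theo}\label{planar}
Assume {\rm(H1)--(H3)}. Then $\Sigma$ is the whole unit sphere and $c^*$ is Lipschitz. Almost surely, for all large $n$,
\begin{equation}\label{rate}
\Big|T_P(x)-\frac{\dist(x,P)}{c^*(e)}\Big|\le C\psi(n)
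\end{equation}
for all $|x|\le n$ and all half-spaces $P=\{y\cdot e\le\alpha\}$ with $|e|=1$ and $|\alpha|\le n$. In particular,
\[s^*(\xi)=\min_{|e|=1,\ e\cdot\xi>0}\frac{c^*(e)}{e\cdot\xi}.\]
\end{theo}

\begin{pf}
Fix $e$ and put $b(r)=\EE T_{P_e}(re)$ for $r\ge0$. By \eqref{lip}, $|b(r)-b(r')|\le C(1+|r-r'|)$.

{\it Step 1: $b$ is almost increasing.} We claim that for $r,h\ge0$,
\begin{equation}\label{incr}
b(r+h)\ge b(r)+ch-C\log(2+r+h).
\end{equation}
Let $t_1=ch-C$, with the constants of \eqref{lin}. If $t_1<0$, then $h$ is bounded and the claim is clear. Otherwise $\{T_{P_e}\le t_1\}\subset P_e+he$, and $T_{P_e}(x)\ge t_1$ at $x=(r+h)e$. Lemma \ref{front} with $t_2=0$ gives
\[T_{P_e+he}(x)\le T_{P_e}(x)-t_1+C\log(2+r+h).\]
Take expectations and use \eqref{stat}.

{\it Step 2: $b$ is almost additive.} Let $r,r'\ge0$, $n=2+r+r'$, $x=(r+r')e$ and $P'=P_e+re$. By \eqref{lin}, there is a constant $C'$ such that $B=B_{C'n}$ contains $B_{L(1+s)}(x)$ for all $s\le\max\{T_{P_e}(x),T_{P'}(x)\}$. Apply Lemma \ref{fluct} at the lattice points near $B$, and use \eqref{lip} and \eqref{stat}. With probability at least $1-1/n$, we get
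\begin{equation}\label{good}
\big|T_{P_e}(y)-b\big((y\cdot e)^+\big)\big|\le C\psi(n)\quad\mbox{for all }y\in B .
\end{equation}
In the periodic case, \eqref{good} follows from \eqref{stat} alone. On the event \eqref{good}, the estimates \eqref{incr} and \eqref{lin} show that, for $y\in B$,
\begin{align*}
T_{P'}(y)=0\ &\Longrightarrow\ y\cdot e\le r+C\ \Longrightarrow\ T_{P_e}(y)\le b(r)+C\psi(n),\\
T_{P_e}(y)\le b(r)\ &\Longrightarrow\ y\cdot e\le r+C\psi(n)\ \Longrightarrow\ T_{P'}(y)\le C\psi(n).
\end{align*}
Apply Lemma \ref{front}, first to $u^{P'}$ with $t_1=0$, and then to $u^{P_e}$ with $t_1=b(r)$. This gives
\[
T_{P_e}(x)\le b(r)+T_{P'}(x)+C\psi(n),\qquad T_{P'}(x)\le\big(T_{P_e}(x)-b(r)\big)^++C\psi(n).
\]
The positive part may be dropped, since $T_{P_e}(x)\ge b(r)-C\psi(n)$ by \eqref{good} and \eqref{incr}. All these arrival times are at most $Cn$, so the exceptional event contributes $O(1)$ to their expectations. By \eqref{stat}, we conclude that
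\begin{equation}\label{add}
|b(r+r')-b(r)-b(r')|\le C\psi(2+r+r').
\end{equation}

{\it Step 3: the speed.} Summing \eqref{add} over dyadic scales shows that $\bar b(r)=\lim_{j\to\infty}2^{-j}b(2^jr)$ exists, and that $|b(r)-\bar b(r)|\le C\psi(2+r)$. By \eqref{add} again, $\bar b$ is additive. Being nonnegative, it is linear. Together with Lemma \ref{fluct}, this proves that $e\in\Sigma$ and
\begin{equation}\label{mean}
|b(r)-r/c^*(e)|\le C\psi(2+r).
\end{equation}

{\it Step 4: uniformity.} Let $P=\{y\cdot e\le\alpha\}$ and $P'=\{y\cdot e'\le\alpha'\}$, and suppose that $|\alpha|,|\alpha'|,|x|,|x'|\le n$. Every point of $\{T_P=0\}\cap B_{Cn}$ lies within distance $C(1+|\alpha-\alpha'|+n|e-e'|)$ of $P'$. By Lemma \ref{front}, \eqref{lip} and symmetry,
\begin{equation}\label{equi}
|T_P(x)-T_{P'}(x')|\le C\big(|x-x'|+|\alpha-\alpha'|+n|e-e'|+\log n\big).
\end{equation}
Taking $\alpha=\alpha'=0$, $x=ne$, $x'=ne'$ and letting $n\to\infty$ shows that $1/c^*$, and hence $c^*$, is Lipschitz.

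For each integer $n$, choose a net of triples $(x,\alpha,e)$, of mesh $1$ in $x$ and $\alpha$ and of mesh $1/n$ in $e$, with $O(n^{2N})$ elements. By Lemma \ref{fluct}, \eqref{stat} and \eqref{mean}, if $C$ is large then \eqref{rate} holds on the net outside an event of probability $O(n^{-2})$. The Borel--Cantelli lemma and \eqref{equi} give \eqref{rate} in general. The formula for $s^*$ follows from Theorem \ref{FGthm}.
\end{pf}

Put $H(q)=|q|\,c^*(q/|q|)$ for $q\ne0$, and $H(0)=0$.

\begin{theo}\label{homog}
Assume {\rm(H1)--(H3)}. Almost surely the following holds. Let $A\subset\R^N$ be any nonempty closed set, and let $u_\ep$ be solutions of {\rm(FB)} with
\[
\delta\,\one_{A/\ep+B_{R_0}}\le u_\ep(0,\cdot)\le m\,\one_{A/\ep+B_{r_\ep}},
\]
where $\delta,m>0$ are fixed and $\ep r_\ep\to0$. Let $\overline T$ be the unique nonnegative Lipschitz viscosity solution of
\begin{equation}\label{eik}
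H(\nabla\overline T)=1\ \mbox{ in }\R^N\setminus A,\qquad\overline T=0\ \mbox{ on }A .
\end{equation}
Then on each compact subset of $\{0\le t<\overline T(x)\}$ we have $u_\ep(t/\ep,x/\ep)=0$ for small $\ep$, while
\[u_\ep(t/\ep,x/\ep)-p(x/\ep)\to0\quad\mbox{locally uniformly in }\{t>\overline T(x)\}.\]
\end{theo}

\begin{pf}
If $\overline T$ is a nonnegative Lipschitz solution of \eqref{eik}, then $Z=1-\me^{-\overline T}$ is bounded and uniformly continuous. It vanishes on $A$ and, by the homogeneity of $H$, solves $Z+H(\nabla Z)=1$ outside $A$. Such a viscosity solution is unique \cite{CL}, and hence so is $\overline T$.

Fix a medium in which \eqref{rate} holds. By \eqref{lip} and \eqref{lin}, every sequence $\ep\to0$ has a subsequence along which $T^\ep=\ep T_{A/\ep}(\cdot/\ep)$ converges locally uniformly. The limit $\overline T$ is nonnegative and Lipschitz, and it vanishes on $A$. In the notation of Lemma \ref{tangent}, \eqref{rate} gives $\tau_h^\ep\to h/H(q)$. That lemma therefore shows, for $x\notin A$, that $H(q)\le1$ if $q\in D^+\overline T(x)$ and that $H(q)\ge1$ if $q\in D^-\overline T(x)$. So $\overline T$ solves \eqref{eik}, and by uniqueness the whole family $T^\ep$ converges. The assertions on $u_\ep$ now follow from Lemma \ref{data}, applied to the set $A/\ep$.
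\end{pf}

\section{Discussion}

We have studied the invasion of a heterogeneous habitat of arbitrary dimension by a population whose range expands by the Stefan law. The outcome can be summarized as follows.

(i) The invasion succeeds exactly when the range at some time becomes large enough to sustain the species, in the sense that $\lambda_1(\Omega(t))<0$. A failing population cannot escape to infinity along a chain of favorable patches.

(ii) In a stationary ergodic habitat, all successful invasions take the same convex shape $\W$. It depends neither on the initial population nor on the particular realization of the habitat.

(iii) In periodic habitats, and in those with finite range of dependence, a single function $c^*$ governs the large scale motion of the fronts. The arrival time of a planar front at distance $r$ is $r/c^*(e)$, up to an error $O(\log r)$ in the first case and $O(r^{1/2}\log^{3/2}r)$ in the second.

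The absence of a restriction on $N$ comes from Proposition \ref{finger}. The instability of zero bounds the accumulated density $w$ wherever the population has stayed small. The Stefan condition then contributes the term $\ell w$ to \eqref{wronsk}, and this term forces $w$ to decay in space. Neither mechanism depends on the dimension.

Several questions remain. For a general ergodic medium we obtain planar speeds in enough directions to determine $\W$, but we do not know whether they exist in every direction. We do not claim that the error terms in \eqref{rate} are optimal. Finally, Proposition \ref{push} uses no comparison argument, so it may also be useful for systems with a common front, such as that of \cite{Wang}, in several dimensions.

\begin{thebibliography}{99}
\small
\bibitem{AC} S. Armstrong and P. Cardaliaguet, Stochastic homogenization of quasilinear Hamilton--Jacobi equations and geometric motions, J. Eur. Math. Soc. 20 (2018), 797--864.
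\bibitem{BHR} H. Berestycki, F. Hamel and L. Roques, Analysis of the periodically fragmented environment model I: Species persistence, J. Math. Biol. 51 (2005), 75--113.
\bibitem{BHRo} H. Berestycki, F. Hamel and L. Rossi, Liouville-type results for semilinear elliptic equations in unbounded domains, Ann. Mat. Pura Appl. 186 (2007), 469--507.
\bibitem{Caf} L. A. Caffarelli, The obstacle problem revisited, J. Fourier Anal. Appl. 4 (1998), 383--402.
\bibitem{Car} J. Carrillo, Entropy solutions for nonlinear degenerate problems, Arch. Ration. Mech. Anal. 147 (1999), 269--361.
\bibitem{CL} M. G. Crandall and P.-L. Lions, Viscosity solutions of Hamilton--Jacobi equations, Trans. Amer. Math. Soc. 277 (1983), 1--42.
\bibitem{DiB} E. DiBenedetto, Continuity of weak solutions to certain singular parabolic equations, Ann. Mat. Pura Appl. 130 (1982), 131--176.
\bibitem{DDG} W. Ding, Y. Du and Z. Guo, The Stefan problem for the Fisher--KPP equation with unbounded initial range, arXiv:2003.10100.
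\bibitem{DDL} W. Ding, Y. Du and X. Liang, Spreading in space-time periodic media governed by a monostable equation with free boundaries, Part 2: Spreading speed, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 36 (2019), 1539--1573.
\bibitem{DG1} Y. Du and Z. Guo, Spreading-vanishing dichotomy in a diffusive logistic model with a free boundary II, J. Differential Equations 250 (2011), 4336--4366.
\bibitem{DG2} Y. Du and Z. Guo, The Stefan problem for the Fisher--KPP equation, J. Differential Equations 253 (2012), 996--1035.
\bibitem{DLi} Y. Du and X. Liang, Pulsating semi-waves in periodic media and spreading speed determined by a free boundary model, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 32 (2015), 279--305.
\bibitem{DL} Y. Du and Z. Lin, Spreading-vanishing dichotomy in the diffusive logistic model with a free boundary, SIAM J. Math. Anal. 42 (2010), 377--405.
\bibitem{DM} Y. Du and Z. Ma, Semi-wave and sharp estimates of propagation for monostable free boundary problems in time-periodic environment, arXiv:2606.15657.
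\bibitem{DMW} Y. Du, H. Matano and K. Wang, Regularity and asymptotic behavior of nonlinear Stefan problems, Arch. Ration. Mech. Anal. 212 (2014), 957--1010.
\bibitem{Duv} G. Duvaut, R\'esolution d'un probl\`eme de Stefan, C. R. Acad. Sci. Paris S\'er. A 276 (1973), 1461--1463.
\bibitem{FG} J. G\"artner and M. I. Freidlin, On the propagation of concentration waves in periodic and random media, Soviet Math. Dokl. 20 (1979), 1282--1286.
\bibitem{GT} D. Gilbarg and N. S. Trudinger, Elliptic Partial Differential Equations of Second Order, Springer, 2001.
\bibitem{Kes} H. Kesten, On the speed of convergence in first-passage percolation, Ann. Appl. Probab. 3 (1993), 296--338.
\bibitem{KM} I. C. Kim and A. Mellet, Homogenization of one-phase Stefan-type problems in periodic and random media, Trans. Amer. Math. Soc. 362 (2010), 4161--4190.
\bibitem{Kin} J. F. C. Kingman, Subadditive ergodic theory, Ann. Probab. 1 (1973), 883--909.
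\bibitem{Liang} X. Liang, Semi-wave solutions of KPP--Fisher equations with free boundaries in spatially almost periodic media, arXiv:1612.06501.
\bibitem{LZ} J. Lin and A. Zlato\v s, Stochastic homogenization for reaction-diffusion equations, Arch. Ration. Mech. Anal. 232 (2019), 813--871.
\bibitem{Ros} L. Rossi, The Freidlin--G\"artner formula for general reaction terms, Adv. Math. 317 (2017), 267--298.
\bibitem{Wang} M. Wang, On some free boundary problems of the prey-predator model, J. Differential Equations 256 (2014), 3365--3394.
\bibitem{WZ} M. Wang and J. Zhao, A free boundary problem for the predator-prey model with double free boundaries, J. Dynam. Differential Equations 29 (2017), 957--979.
\bibitem{Wei} H. F. Weinberger, On spreading speeds and traveling waves for growth and migration models in a periodic habitat, J. Math. Biol. 45 (2002), 511--548.
\bibitem{ZZ} Y. P. Zhang and A. Zlato\v s, Long time dynamics for combustion in random media, arXiv:2008.02391.
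\bibitem{Z} A. Zlato\v s, Propagation of reactions in inhomogeneous media, Comm. Pure Appl. Math. 70 (2017), 884--949.
\end{thebibliography}

\end{document}
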